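# Simplicity of $C^*$-algebras, their higher Hochschild cohomology, and completely bounded module maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a simple unital $C^*$-algebra. Sakai proved in 1968 that every derivation of $A$ is inner, i.e., $H^1(A,A)=0$. Whether the higher groups vanish has, to our knowledge, remained open even for Cuntz algebras and UHF algebras. We settle this problem in the completely bounded setting: $H^n_{cb}(A,A)=0$ for all $n\ge 1$, with no further hypothesis on $A$. For bounded cohomology, we prove that $H^n(A,A)=0$ for all $n\ge1$ if $A$ is purely infinite, and that $H^2(A,A)=0$ if $A$ is nuclear. Consequently, the multiplication of $A$ is stable under small completely bounded perturbations. We also show that $H^n(A,A)=0$ for all $n\geq 1$ when $A$ is a uniform Roe algebra, which answers a question of Lorentz. The proofs pass from the projective to the Haagerup tensor product, and let tensors act as completely bounded module maps.

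## 1 Introduction

Let $A$ be a $C^*$-algebra. We study its bounded Hochschild cohomology groups $H^n(A,A)$ and their completely bounded counterparts $H^n_{cb}(A,A)$. The first group classifies outer derivations, while the second and third control perturbations of the product [J2, RT].

For a von Neumann algebra $M$, Christensen and Sinclair proved that $H^n_{cb}(M,M)=0$ for all $n\geq 1$; cf. [CS2, SS]. The vanishing theorems for $C^*$-algebras in [J1] and [CES] likewise concern dual coefficient modules. These arguments produce primitives as $w^*$-limits, which need not take values in $A$.

In degree one this difficulty has been overcome in important cases. Sakai [S] proved that $H^1(A,A)=0$ for simple unital $A$. The work of Elliott [E1] and Akemann–Pedersen [AP] shows that, among separable unital algebras, the only other examples arise by forming direct sums and adding continuous trace summands. Among non-separable algebras, Lorentz–Willett [LW] treated uniform Roe algebras. Much less is known for $n\ge2$. We are not aware of an infinite-dimensional separable simple unital $C^*$-algebra for which $H^2(A,A)$ or $H^2_{cb}(A,A)$ had been determined. For uniform Roe algebras the question was raised by Lorentz [L], who obtained equivalent conditions for vanishing but left it undecided.

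Our treatment of Roe algebras draws on Neufang's work [N] on the Arens regularity of $A\otimes_\gamma A$. He trades the projective tensor product for the Haagerup tensor product, and represents tensors as completely bounded module maps, so that multiplication becomes composition. The structure of $A$ then enters through automatic normality and the Phillips property. We work with tensors $\sum b_i\otimes c_i$ with $\sum b_ic_i=1$, each of which gives a homotopy of the Hochschild complex. For Roe algebras, the Phillips property keeps the homotopy inside $A$, and automatic normality shows that it has the desired effect. For simple algebras, we show that the orbit of an operator under these module maps contains almost intertwiners, in the completely bounded *norm*. Thus no $w^*$-limit is needed.

Section 2 collects the results that we quote. Section 3 treats uniform Roe algebras. Section 4 contains the main result, Theorem 4.1, which extends Sakai's theorem to all degrees in the completely bounded setting. It also gives the bounded version in all degrees for purely infinite algebras, and in degree two for nuclear ones. We do not settle the remaining bounded cases, which include the problem of Kadison and Ringrose for $\mathrm{II}_1$ factors.

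## 2 Preliminaries

Throughout, $A$ is a unital $C^*$-algebra. An $n$-cochain is a bounded $n$-linear map from $A^n$ to a Banach $A$-bimodule, which is $A$ unless stated otherwise. A $0$-cochain is an element of the module. The coboundary is
$$\partial\phi(a_0,\dots,a_n)=a_0\phi(a_1,\dots,a_n)+\sum_{i=1}^n(-1)^i\phi(a_0,\dots,a_{i-1}a_i,\dots,a_n)+(-1)^{n+1}\phi(a_0,\dots,a_{n-1})a_n .$$
Cochains act on matrices by
$$\phi(x_1,\dots,x_n)_{ij}=\sum\phi\big((x_1)_{ik_1},(x_2)_{k_1k_2},\dots,(x_n)_{k_{n-1}j}\big).$$
We write $\|\phi\|_k$ for the norm on $k\times k$ matrices, and $\|\phi\|_{cb}=\sup_k\|\phi\|_k$. The groups $H^n(A,A)$ are computed from all cochains, i.e., from maps on projective tensor powers of $A$. The groups $H^n_{cb}(A,A)$ are computed from those with $\|\phi\|_{cb}<\infty$, i.e., from completely bounded maps on Haagerup tensor powers.

In either norm, summing a geometric series gives the following.

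**Lemma 2.1.** *Suppose that for each $n$-cocycle $\phi$ there is $\psi$ with $\|\psi\|\le C\|\phi\|$ and $\|\phi-\partial\psi\|\le\frac12\|\phi\|$. Then each $n$-cocycle $\phi$ has a primitive of norm at most $2C\|\phi\|$.*

Let $\mathcal V$ be the set of finite columns $v=(v_i)$ over $A$ with $\sum v_i^*v_i=1$. For $v\in\mathcal V$ put
$$h_v\phi(a_1,\dots,a_{n-1})=\sum_i v_i^*\phi(v_i,a_1,\dots,a_{n-1}).$$
If $v$ has length $k$, then $\|h_v\phi\|\le\|\phi\|_k$. Also $\|h_v\phi\|_{cb}\le\|\phi\|_{cb}$. For a cocycle $\phi$, expanding $\sum v_i^*\,\partial\phi(v_i,a_1,\dots,a_n)=0$ gives
$$(\phi-\partial h_v\phi)(a_1,\dots,a_n)=\sum_i v_i^*\phi(v_ia_1,a_2,\dots,a_n)-a_1\,h_v\phi(a_2,\dots,a_n).\tag{1}$$

Suppose that $A\subseteq B(\mathcal H)$ and that $\rho:A\to B(\mathcal K)$ is a unital representation. As in [N], the formula $\Theta(a\otimes b)T=\rho(a)Tb$ defines a contractive homomorphism from $A\otimes_hA^{op}$ to the completely bounded $(\rho(A)',A')$-module maps on $B(\mathcal H,\mathcal K)$. We write
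$$T_v=\Theta\Big(\sum_i v_i^*\otimes v_i\Big)T=\sum_i\rho(v_i)^*Tv_i\qquad(v\in\mathcal V).$$
These maps form a convex semigroup of contractions. Indeed, $(T_v)_w=T_u$ for $u=(v_iw_j)$, and convex combinations are obtained by stacking scaled columns. Since the column $(\rho(v_i))$ is an isometry,
$$T_v^*T_v\le\sum_i v_i^*T^*Tv_i.\tag{2}$$

We shall use the following known results.

**Theorem 2.2.**

(a) [CS1] *If $\phi:A^n\to B(\mathcal H)$ is completely contractive, then $\phi(a_1,\dots,a_n)=S^*\rho(a_1)\sigma(a_2,\dots,a_n)$. Here $\rho$ is a unital representation on some $\mathcal K$, $S\in B(\mathcal H,\mathcal K)$ is a contraction, and $\sigma:A^{n-1}\to B(\mathcal H,\mathcal K)$ is completely contractive (a contraction if $n=1$).*

(b) [Ham] *$A$ is a unital subalgebra of an injective $C^*$-algebra $I$, its injective envelope. Every unital completely positive map on $I$ which is completely isometric on $A$ is completely isometric.*

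(c) [H1, J1, Co, E2, Ch] *If $A$ is nuclear and represented on $\mathcal L$, then $H^n(A,B(\mathcal L))=0$ for $n\ge1$, and $A''$ is injective. If $N\subseteq B(\mathcal L)$ is an injective von Neumann algebra and $T\in B(\mathcal L)$, there is $z\in N'$ with $\|T-z\|\le\|\partial T|_N\|$.*

(d) [BL, Theorem 3.3.1] *Every unital operator $A$-bimodule embeds completely isometrically as a sub-bimodule of some $B(\mathcal L)$, where $A$ acts through a unital representation on $\mathcal L$.*

(e) [AAP, Proposition 2.2] *Given a pure state $\omega$, a finite set $F\subseteq A$ and $\eta>0$, there is a positive $e\in A$ of norm one with $\|eae-\omega(a)e^2\|\le\eta$ for all $a\in F$.*

(f) [R, Chapters 4 and 6] *If $A$ is simple and purely infinite, it contains arbitrarily many isometries with orthogonal ranges, and its ultrapowers are simple.*

(g) [P] *(The Phillips property of $c_0$.) If $(\mu_k)$ is $w^*$-null in $\ell_\infty^*$, then $\|\mu_k|_{c_0}\|\to0$.*

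## 3 The case of uniform Roe algebras

Let $X$ be a discrete metric space of bounded geometry. Put $D=\ell_\infty(X)\subseteq B(\ell_2(X))$, and let $e_x$ be the minimal projections of $D$. The space
$$B_k=\{T: e_xTe_y=0\text{ whenever }d(x,y)>k\}$$
is $w^*$-closed. The uniform Roe algebra $A=C^*_u(X)$ is the norm closure of $\bigcup_kB_k$. It contains $D$ and the compact operators.

**Theorem 3.1.** *We have $H^n(C_u^*(X),C^*_u(X))=0$ for all $n\ge1$.*

We use the tensor $\sum_xe_x\otimes e_x$ in the extended Haagerup tensor product $D\otimes_{eh}D$. The first point is that it does not lead out of $A$.

**Lemma 3.2.** *If $\beta:D\times D\to A$ is bounded and bilinear, then $\sum_x\beta(e_x,e_x)$ is $w^*$-convergent. Its sum lies in $A$ and has norm at most $\|\beta\|$.*

*Proof.* Averaging over signs gives $\|\sum_{x\in F}\lambda_x\beta(e_x,e_x)\|\le\|\beta\|$ for finite $F$ and $|\lambda_x|\le1$. So the series converges unconditionally in the $w^*$-topology to some $T$ with $\|T\|\le\|\beta\|$.

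Suppose that $\operatorname{dist}(T,A)>\varepsilon>0$. There are normal functionals $\omega_k$ of norm one which vanish on $B_k$ and satisfy $|\omega_k(T)|>\varepsilon$. They tend to $0$ pointwise on $A$, so the forms $\beta_k=\omega_k\circ\beta$ tend to $0$ pointwise. After passing to a subsequence, we find disjoint finite sets $F_k$ with $|\sum_{x\in F_k}\beta_k(e_x,e_x)|>\varepsilon/2$. Averaging over signs yields contractions $f_k\in D$, supported on $F_k$, with $|\beta_k(f_k,f_k)|>\varepsilon/2$.

For $\lambda\in\ell_\infty$ put $f_\lambda=\sum\lambda_kf_k$. Theorem 2.2(g), applied to the functionals $\mu\mapsto\beta_k(f_\lambda,f_\mu)$, gives $\beta_k(f_\lambda,f_k)\to0$ for each $\lambda$. Applying it again, to $\lambda\mapsto\beta_k(f_\lambda,f_k)$, gives $\beta_k(f_k,f_k)\to0$. This is a contradiction. ∎

Call an $n$-cochain *$j$-reduced* if it vanishes whenever one of its first $j$ arguments lies in $D$. Call it *modular at $i$* if, for all $f\in D$,
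$$\phi(\dots,a_if,a_{i+1},\dots)=\phi(\dots,a_i,fa_{i+1},\dots).$$
For $i=0$ this means $f\phi(a_1,\dots)=\phi(fa_1,\dots)$, and for $i=n$ it means $\phi(\dots,a_nf)=\phi(\dots,a_n)f$. Inserting $f$ as an argument in $\partial\phi=0$ shows that a $j$-reduced cocycle is modular at $0,\dots,j-1$. If $j=n$, it is modular at $n$ as well.

**Lemma 3.3** (automatic normality). *If $\phi$ is modular at $0,\dots,j-1$, where $1\le j\le n$, then $\phi(a_1,\dots,a_n)=\sum_x\phi(a_1,\dots,a_je_x,\dots,a_n)$ in the $w^*$-topology.*

*Proof.* Fix $y\in X$. We claim that for $i\le j$ and $\varepsilon>0$ there is a finite set $G$ with
$$\|e_y\phi(a_1,\dots,a_{i-1},(1-1_G)b_i,b_{i+1},\dots,b_n)\|\le\varepsilon$$
for all contractions $b_i,\dots,b_n$. For $i=1$ take $G=\{y\}$. If the claim holds for some $i<j$, we may replace $a_i$ by $1_Ga_i$ with a small error. This operator has finite rank, so $\|1_Ga_i(1-1_{G'})\|$ is small for large finite $G'$. Modularity at $i$ then gives the claim for $i+1$.

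Now take $i=j$, and note that $1_Ga_j(1-1_F)\to0$ in norm as $F\uparrow X$. Thus $e_y\phi(\dots,a_j(1-1_F),\dots)\to0$ for each $y$, which suffices by boundedness. ∎

*Proof of Theorem 3.1.* We first follow the inductive scheme of [JKR]. Let $\phi$ be a $j$-reduced cocycle, where $0\le j<n$, and put
$$\chi(a_1,\dots,a_{n-1})=\sum_x\phi(a_1,\dots,a_je_x,e_x,a_{j+1},\dots,a_{n-1}).$$
For $j=0$ this means $\sum_xe_x\phi(e_x,a_1,\dots,a_{n-1})$. By Lemma 3.2, $\chi$ is a bounded $A$-valued cochain. It is $j$-reduced, and modular at $0,\dots,j-1$.

We claim that $\phi'=\phi-(-1)^j\partial\chi$ is $(j+1)$-reduced. For $j=0$, the computation leading to (1) gives
$$\phi'(a_1,\dots,a_n)=\sum_xe_x\phi(e_xa_1,a_2,\dots,a_n)-a_1\chi(a_2,\dots,a_n),$$
which vanishes for $a_1\in D$. For $j\ge1$, sum the identities $\partial\phi(a_1,\dots,a_je_x,e_x,a_{j+1},\dots,a_n)=0$ over $x$. The terms with $e_x$ in position $j$ vanish. Using Lemma 3.3, we obtain
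$$\phi'(a_1,\dots,a_n)=\sum_x\phi(\dots,a_je_x,e_xa_{j+1},\dots)-(-1)^j\Big[a_1\chi(a_2,\dots,a_n)+\sum_{l=1}^j(-1)^l\chi(\dots,a_la_{l+1},\dots)\Big].$$
If $a_{j+1}\in D$, the first sum cancels the term $l=j$, and the other terms vanish. If $a_i\in D$ with $i\le j$, the two terms in which $a_i$ is absorbed cancel by modularity at $i-1$, and the other terms vanish. This proves the claim.

By induction we may assume that $\phi$ is $n$-reduced. Fix a unit vector $\xi_0\in\ell_2(X)$, and put $r_\eta=\langle\,\cdot\,,\eta\rangle\xi_0\in A$. The classical formula
$$\langle\psi(a_1,\dots,a_{n-1})\xi,\eta\rangle=\langle\phi(r_\eta,a_1,\dots,a_{n-1})\xi,\xi_0\rangle$$
defines a bounded cochain with values in $B(\ell_2(X))$. Since $r_\eta a=r_{a^*\eta}$, the identity $\partial\phi(r_\eta,a_1,\dots,a_n)=0$ says that $\phi=\partial\psi$.

If $n=1$, then $\psi$ commutes with $D$, so $\psi\in D\subseteq A$. If $n\ge2$, then $\psi$ inherits modularity at every position. Let $a_1,\dots,a_{n-1}\in B_k$. Moving the indicator functions of balls around $x$ from left to right, we see that $e_x\psi(a_1,\dots,a_{n-1})e_y=0$ whenever $d(x,y)>(n-1)k$. By continuity, $\psi$ takes values in $A$. ∎

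## 4 The case of simple $C^*$-algebras

Our main result is the following.

**Theorem 4.1.** *Let $A$ be a simple unital $C^*$-algebra.*

(i) *$H^n_{cb}(A,A)=0$ for all $n\ge1$. Every completely bounded cocycle $\phi$ has a primitive $\psi$ with $\|\psi\|_{cb}\le2\|\phi\|_{cb}$.*

(ii) *If $A$ is purely infinite, then $H^n(A,A)=0$ for all $n\ge1$. Every $n$-cocycle $\phi$ has a primitive $\psi$ with $\|\psi\|\le2(n+1)\|\phi\|$.*

(iii) *If $A$ is nuclear, then $H^2(A,A)=0$.*

**Example 4.2.** Part (i) applies to $C_r^*(\mathbb F_2)$. Part (ii) applies to the Cuntz algebras, all unital Kirchberg algebras, and the Calkin algebra. Part (iii) applies to UHF algebras, irrational rotation algebras, and the Jiang–Su algebra.

**Corollary 4.3.** *There are universal constants $\varepsilon_0,C>0$ with the following property. Let $A$ be simple and unital with product $m$, and let $m'$ be an associative product on $A$ with $\|m'-m\|_{cb}<\varepsilon_0$. Then there is an algebra isomorphism $T:(A,m')\to(A,m)$ with $\|T-\mathrm{id}\|_{cb}\le C\|m'-m\|_{cb}$. If $A$ is purely infinite, the same holds with ordinary norms.*

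*Proof.* We use the iteration of [J2, RT]. Put $\mu=m'-m$. Associativity gives $\|\partial\mu\|\le2\|\mu\|^2$, in either norm. Theorem 4.1, in degrees three and two, yields $\mu=\partial\psi+\nu$ with $\|\psi\|=O(\|\mu\|)$ and $\|\nu\|=O(\|\mu\|^2)$. Transporting $m'$ by $\mathrm{id}+\psi$ gives a product at distance $O(\|\mu\|^2)$ from $m$. All constants are universal, and for small $\varepsilon_0$ the successive transformations converge to the required $T$. ∎

For the rest of the paper, $A$ is simple and unital. We represent its injective envelope faithfully, so that $A\subseteq I\subseteq B(\mathcal H)$, and fix a conditional expectation $E:B(\mathcal H)\to I$. Injective envelopes were first used to study derivations in [HOS].

Simplicity enters through the following lemma. Its proof is a separation argument in the spirit of [M].

**Lemma 4.4.** *Let $y\in M_k(I)$ be self-adjoint, and let $\lambda<\max\operatorname{sp}(y)$. Then there are $x_1,\dots,x_m\in M_{k,1}(A)$ with $\sum x_j^*x_j=1$ and $\sum x_j^*yx_j\ge\lambda$.*

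*Proof.* Let $\mathcal C\subseteq I$ be the convex cone of finite sums $\sum x_j^*(y-\lambda)x_j$, where $x_j\in M_{k,1}(A)$. If such a sum is positive and invertible, then so is $b=\sum x_j^*x_j$, and the columns $x_jb^{-1/2}$ have the required properties.

Otherwise, the Hahn–Banach theorem gives a state $f$ on $I$ with $f\le0$ on $\mathcal C$. Let $(\pi,\xi)$ be its GNS representation, and let $\Psi$ be the compression of $\pi$ to $\overline{\pi(A)\xi}$. The restriction of $\Psi$ to $A$ is a unital representation, which is faithful since $A$ is simple. By Theorem 2.2(b), $\Psi$ is a unital complete isometry on $I$. For $x\in M_{k,1}(A)$ we have
$$\langle\Psi(y-\lambda)\pi(x)\xi,\pi(x)\xi\rangle=f(x^*(y-\lambda)x)\le0 .$$
Hence $\Psi(y)\le\lambda$, and so $y\le\lambda$, a contradiction. ∎

The next theorem is the heart of the argument.

**Theorem 4.5.** *Let $\rho:A\to B(\mathcal K)$ be a unital representation, and let $S\in B(\mathcal H,\mathcal K)$ satisfy $S^*\rho(A)S\subseteq I$. For each $\varepsilon>0$ there is $v\in\mathcal V$ such that the map $a\mapsto\rho(a)S_v-S_va$ has completely bounded norm at most $\varepsilon$.*

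*Proof.* Let $\mathcal E$ be the linear span of $\rho(A)SA$, so that $\mathcal E^*\mathcal E\subseteq I$. The orbit $\mathcal O=\{S_v:v\in\mathcal V\}\subseteq\mathcal E$ is convex and invariant under the maps $R\mapsto R_w$. Put $c=\inf\{\|R\|^2:R\in\mathcal O\}$ and $\eta=\varepsilon^2/16$. We first observe:
$$R\in\mathcal O,\quad y\in I_+,\quad R^*R+y\le c+\eta\quad\Longrightarrow\quad\|y\|\le\eta.\tag{3}$$
Indeed, if $\eta<\lambda<\|y\|$, then Lemma 4.4 gives $u\in\mathcal V$ with $\sum u_i^*yu_i\ge\lambda$. By (2), we get $\|R_u\|^2\le c+\eta-\lambda<c$, which is impossible.

Choose $T\in\mathcal O$ with $\|T\|^2\le c+\eta$. For $w\in\mathcal V$ put $R=\frac12(T+T_w)\in\mathcal O$ and $Z_i=Tw_i-\rho(w_i)T$. The cross terms cancel in the identity
$$4R^*R+\sum_iZ_i^*Z_i=2T^*T+T_w^*T_w+\sum_iw_i^*T^*Tw_i ,$$
whose right-hand side is at most $4(c+\eta)$. Hence $\|\sum Z_i^*Z_i\|\le4\eta$, by (3).

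Any contractive column $x$ over $A$ becomes an element of $\mathcal V$ when the entry $(1-x^*x)^{1/2}$ is appended. So, writing $T$ also for its diagonal amplifications,
$$\|Tx-\rho(x)T\|\le2\sqrt\eta\qquad\text{for every contractive column }x.\tag{4}$$

Now let $a\in M_k(A)$ be a contraction, and put $Y=\rho(a)T-Ta$. For $x_j\in M_{k,1}(A)$ we have
$$Yx_j=\rho(a)\big(Tx_j-\rho(x_j)T\big)+\big(\rho(ax_j)T-Tax_j\big).$$
If $\sum x_j^*x_j=1$, we apply (4) to the stacked columns $(x_j)_j$ and $(ax_j)_j$. This gives $\|\sum x_j^*Y^*Yx_j\|\le16\eta$. Since $Y^*Y\in M_k(I)$, Lemma 4.4 yields $\|Y\|^2\le16\eta=\varepsilon^2$. ∎

Together with Lemma 2.1, the following proves Theorem 4.1(i).

**Theorem 4.6.** *For every completely bounded $n$-cocycle $\phi$ and every $\varepsilon>0$, there is $v\in\mathcal V$ with $\|\phi-\partial h_v\phi\|_{cb}\le\varepsilon$.*

*Proof.* We may assume that $\|\phi\|_{cb}\le1$. By Theorem 2.2(a),
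$$\phi(a_1,\dots,a_n)=S_0^*\rho_0(a_1)\sigma_0(a_2,\dots,a_n),$$
where $\rho_0$ acts on some $\mathcal K_0$. We modify this factorization so that Theorem 4.5 applies.

Regard $S_0$ and the values of $\rho_0$ and $\sigma_0$ as operators on $\mathcal H\oplus\mathcal K_0$. By Stinespring's theorem,
$$E(P_{\mathcal H}T|_{\mathcal H})=W^*\tau(T)W\qquad(T\in B(\mathcal H\oplus\mathcal K_0))$$
for a representation $\tau$ and an isometry $W$. Let $\mathcal K$ be the range of $\tau(\rho_0(1))$, and put
$$\rho(a)=\tau(\rho_0(a))|_{\mathcal K},\qquad S=\tau(S_0)W,\qquad\sigma(\cdot)=\tau(\sigma_0(\cdot))W .$$
Then $\sigma$ is completely contractive, and $S^*\rho(a)S=E(S_0^*\rho_0(a)S_0)\in I$. Since $E$ fixes $A$, we still have $\phi(a_1,\dots,a_n)=S^*\rho(a_1)\sigma(a_2,\dots,a_n)$. Formula (1) now reads
$$(\phi-\partial h_v\phi)(a_1,\dots,a_n)=\big(S_v^*\rho(a_1)-a_1S_v^*\big)\,\sigma(a_2,\dots,a_n).$$
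It remains to choose $v$ by Theorem 4.5 and take adjoints. ∎

For part (ii) we must pass from the projective to the Haagerup tensor product. In [N] this step is made by Grothendieck's theorem. Here we average over isometries, as in the reduction for properly infinite von Neumann algebras in [CES], but only finitely often.

**Lemma 4.7.** *Let $A$ be purely infinite, let $\phi$ be an $n$-cocycle, and let $N\in\mathbb N$. Then there is a cochain $\chi$ with $\|\chi\|\le n\|\phi\|$ and $\|\phi-\partial\chi\|_N\le\|\phi\|$.*

*Proof.* Choose isometries $t_1,\dots,t_N\in A$ with orthogonal ranges. Let $s_0,\dots,s_n$ be independent and uniformly distributed among them, and write $\mathbb E$ for the average. Put $b_i=s_{i-1}a_is_i^*$, and define
$$\begin{aligned}
\chi_j(a_1,\dots,a_{n-1})&=\mathbb E\,s_0^*\phi(b_1,\dots,b_j,s_j,a_{j+1},\dots,a_{n-1})&&(0\le j<n),\\
\phi_j(a_1,\dots,a_n)&=\mathbb E\,s_0^*\phi(b_1,\dots,b_j,s_ja_{j+1},a_{j+2},\dots,a_n)&&(0\le j<n),\\
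\phi_n(a_1,\dots,a_n)&=\mathbb E\,s_0^*\phi(b_1,\dots,b_n)s_n,
\end{aligned}$$
and $\phi_{-1}=\phi$. Write $\partial\chi_j=F_j+L_j$, where $F_j$ consists of the first $j+1$ terms of the coboundary. Put $F_{-1}=L_n=0$. For $0\le j\le n$, expanding
$$\mathbb E\,s_0^*\,\partial\phi(b_1,\dots,b_j,s_j,a_{j+1},\dots,a_n)=0$$
gives $F_{j-1}+(-1)^j(\phi_{j-1}-\phi_j)-L_j=0$. The alternating sum of these identities is $\phi-\phi_n=\partial\chi$, where $\chi=\sum_{j<n}(-1)^j\chi_j$. Clearly $\|\chi\|\le n\|\phi\|$.

To estimate $\phi_n$, consider the random row $V=(\epsilon_rt_{\gamma(r)})_{r=1}^N$, where the signs $\epsilon_r$ and the permutation $\gamma$ are uniform and independent. Then $V^*V=1_N$, and the entries of $V$ satisfy
$$\mathbb E\,[V(r)^*\otimes V(r')]=\delta_{rr'}\,\frac1N\sum_it_i^*\otimes t_i .$$
Hence, for independent copies $V_0,\dots,V_n$ of $V$ and $x_i\in M_N(A)$,
$$\phi_n(x_1,\dots,x_n)=\mathbb E\;V_0^*\,\phi(V_0x_1V_1^*,\dots,V_{n-1}x_nV_n^*)\,V_n .$$
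The arguments on the right lie in $A$, so $\|\phi_n\|_N\le\|\phi\|$. ∎

*Proof of Theorem 4.1(ii).* Fix $n$. We claim that, for some $N$, every $n$-cocycle $\phi$ with $\|\phi\|_N\le1$ admits $\psi$ with $\|\psi\|\le1$ and $\|\phi-\partial\psi\|\le\frac12$.

Suppose not, and choose a counterexample $\phi^N$ for each $N$. Let $\mathcal U$ be a free ultrafilter on $\mathbb N$. The ultrapower $A_{\mathcal U}$ is simple by Theorem 2.2(f), and $\Phi=(\phi^N)_{\mathcal U}$ is a cocycle on it with $\|\Phi\|_{cb}\le1$. Theorem 4.6, applied to $A_{\mathcal U}$, gives a column $v$ of some length $k$ with $v^*v=1$ and $\|\Phi-\partial h_v\Phi\|\le\frac14$. Represent $v$ by columns $v^N\in\mathcal V$ of length $k$. Then $\|h_{v^N}\phi^N\|\le1$ for $N\ge k$, and
$$\lim_{\mathcal U}\|\phi^N-\partial h_{v^N}\phi^N\|=\|\Phi-\partial h_v\Phi\|\le\tfrac14 .$$
This contradicts the choice of the $\phi^N$, and proves the claim.

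By the claim and Lemma 4.7, the hypothesis of Lemma 2.1 holds with $C=n+1$. ∎

For part (iii), consider the operator $A$-bimodule $Q=I/A$, with its natural involution and the quotient map $q:I\to Q$. Call a derivation $\delta:A\to Q$ *liftable* if $\delta=q\circ\psi$ for a bounded linear map $\psi:A\to I$. Inner derivations are liftable.

The next lemma uses the variation $u\mapsto ue^{itb}$ from Haagerup's proof of the non-commutative Grothendieck inequality [H2].

**Lemma 4.8.** *Let $\delta:A\to Q$ be a liftable derivation with $\delta(a^*)=\delta(a)^*$ for all $a$, and let $\varepsilon>0$. Then there are $Y\in Q$ with $\|Y\|\le\|\delta\|$, and $v\in\mathcal V$, such that*
$$\Big\|\sum_iv_i^*(\delta-\partial Y)(b)v_i\Big\|\le\varepsilon\|b\|\qquad(b\in A).$$

*Proof.* Let $\psi$ be a lift of $\delta$, and let $\eta>0$. Let $\kappa$ be the supremum of $\max\operatorname{sp}(\operatorname{Im}(u^*\psi(u)))$ over all unitaries $u\in A$. Choose $u$ for which this quantity exceeds $\kappa-\eta$, and put $y=u^*\psi(u)$. By Lemma 4.4, there is $v\in\mathcal V$ with $\sum v_i^*(\operatorname{Im}y)v_i\ge\kappa-\eta$.

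Let $b\in A$ be a self-adjoint contraction, and put $z=u^*\psi(ub)-by$. For real $t$, Taylor's formula gives
$$\|e^{-itb}u^*\psi(ue^{itb})-y-itz\|\le2t^2\|\psi\| .$$
Hence $\operatorname{Im}y+t\operatorname{Re}z\le\kappa+2t^2\|\psi\|$. Averaging with $v$ and taking $t=\pm\sqrt\eta$, we obtain
$$\Big\|\sum_iv_i^*(\operatorname{Re}z)v_i\Big\|\le(1+2\|\psi\|)\sqrt\eta .$$

Put $Y=q(y)=u^*\delta(u)$. Since $\delta(u^*u)=0$, we have $Y^*=-Y$. Therefore $q(z)=\delta(b)+Yb-bY=(\delta-\partial Y)(b)$ is self-adjoint, and so equals $q(\operatorname{Re}z)$. The assertion follows by taking $\eta$ small and splitting a general $b$ into real and imaginary parts. ∎

**Lemma 4.9.** *Let $A$ be nuclear, and let $\delta:A\to Q$ be a bounded derivation. Suppose that $\|\sum v_i^*\delta(b)v_i\|\le\varepsilon\|b\|$ for all $b\in A$, where $v\in\mathcal V$ and $\varepsilon>0$. Then there is $Y\in Q$ with $\|Y\|\le2\|\delta\|$ and $\|\delta-\partial Y\|\le4\varepsilon$.*

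*Proof.* By Theorem 2.2(d), we may regard $A$ and $Q$ as contained in some $B(\mathcal L)$. Put $M=A''$. By Theorem 2.2(c) and Kaplansky's density theorem, $\delta=\partial X$ for some $X\in B(\mathcal L)$ with $\|X\|\le\|\delta\|$, and
$$\Big\|\sum_iv_i^*(bX-Xb)v_i\Big\|\le\varepsilon\|b\|\qquad(b\in M).\tag{5}$$

Fix a pure state $\omega$ of $A$. Multiplying $v$ by a scalar unitary matrix does not change the map $T\mapsto T_v=\sum v_i^*Tv_i$. So we may assume that $\omega(v_i^*v_j)=\lambda_i\delta_{ij}$ with $\lambda_i\geq0$. Given $\eta>0$, apply Theorem 2.2(e) to the elements $v_i^*v_j$. Let $p\in M$ be the spectral projection of the resulting $e$ for the interval $[\frac12,1]$. Then $\|pv_i^*v_jp-\lambda_i\delta_{ij}p\|\le4\eta$.

For a contraction $a\in pMp$, put $b=\sum_{\lambda_i>0}\lambda_i^{-1}v_iav_i^*$. As $\eta\to0$ we have, uniformly in $a$,
$$\|b\|\le1+o(1),\qquad bv_jp=v_ja+o(1),\qquad pv_j^*b=av_j^*+o(1).$$
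The last two relations also hold when $\lambda_j=0$, because then $\|v_jp\|=o(1)$. Fix $\eta$ sufficiently small. Compressing (5) by $p$ shows that $\|[a,pX_vp]\|\le2\varepsilon$ for all contractions $a\in pMp$. The algebra $pMp$ is injective, and its commutant on $p\mathcal L$ is $M'p$. So Theorem 2.2(c) gives $z\in M'$ with $\|pX_vp-zp\|\le2\varepsilon$.

The element $f=(e-\frac12)_+\in A$ is non-zero and satisfies $pf=f$. Since $A$ is simple, there are $c_j\in A$ such that $w=(fc_j)\in\mathcal V$. As $pw_j=w_j$ and $z_w=z$, we get $\|(X_v)_w-z\|\le2\varepsilon$. Write $(X_v)_w=X_u$ with $u\in\mathcal V$, and put
$$Y=X-X_u=\sum_lu_l^*\delta(u_l)\in Q .$$
Then $\|Y\|\le2\|\delta\|$, and $\delta-\partial Y=\partial(X_u-z)$ has norm at most $4\varepsilon$. ∎

We can now finish the proof of Theorem 4.1.

*Proof of Theorem 4.1(iii).* Let $\delta:A\to Q$ be a liftable derivation. Write $\delta=\delta_1+i\delta_2$, where the $\delta_k$ are $*$-preserving liftable derivations of norm at most $\|\delta\|$. Applying Lemmas 4.8 and 4.9 to each of them gives $Y\in Q$ with $\|Y\|\le14\|\delta\|$ and $\|\delta-\partial Y\|\le\frac12\|\delta\|$. The remainder is again liftable. Iterating as in Lemma 2.1, we conclude that every liftable derivation is inner.

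Now let $\phi:A^2\to A$ be a cocycle. By Theorem 2.2(c), $\phi=\partial\psi_0$ for a bounded linear map $\psi_0:A\to B(\mathcal H)$. Since $E$ is an $A$-bimodule map, $\psi=E\circ\psi_0:A\to I$ also satisfies $\partial\psi=\phi$. As $\phi$ takes values in $A$, the map $q\circ\psi$ is a liftable derivation. Hence $q\circ\psi=\partial(q(y))$ for some $y\in I$. Then $\psi-\partial y$ takes values in $A$, and its coboundary is $\phi$. ∎

## References

[AAP] C. A. Akemann, J. Anderson, G. K. Pedersen, *Excising states of $C^*$-algebras*, Canad. J. Math. 38 (1986).

[AP] C. A. Akemann, G. K. Pedersen, *Central sequences and inner derivations of separable $C^*$-algebras*, Amer. J. Math. 101 (1979).

[BL] D. P. Blecher, C. Le Merdy, *Operator Algebras and Their Modules*, Oxford University Press, 2004.

[Ch] E. Christensen, *Perturbations of operator algebras II*, Indiana Univ. Math. J. 26 (1977).

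[CES] E. Christensen, E. G. Effros, A. M. Sinclair, *Completely bounded multilinear maps and $C^*$-algebraic cohomology*, Invent. Math. 90 (1987).

[CS1] E. Christensen, A. M. Sinclair, *Representations of completely bounded multilinear operators*, J. Funct. Anal. 72 (1987).

[CS2] E. Christensen, A. M. Sinclair, *Module mappings into von Neumann algebras and injectivity*, Proc. London Math. Soc. 71 (1995).

[Co] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).

[E1] G. A. Elliott, *Some $C^*$-algebras with outer derivations III*, Ann. of Math. 106 (1977).

[E2] G. A. Elliott, *On approximately finite-dimensional von Neumann algebras II*, Canad. Math. Bull. 21 (1978).

[H1] U. Haagerup, *All nuclear $C^*$-algebras are amenable*, Invent. Math. 74 (1983).

[H2] U. Haagerup, *The Grothendieck inequality for bilinear forms on $C^*$-algebras*, Adv. Math. 56 (1985).

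[Ham] M. Hamana, *Injective envelopes of $C^*$-algebras*, J. Math. Soc. Japan 31 (1979).

[HOS] M. Hamana, T. Okayasu, K. Saitô, *Extensions of derivations and automorphisms from $C^*$-algebras to their injective envelopes*, Tôhoku Math. J. 34 (1982).

[J1] B. E. Johnson, *Cohomology in Banach algebras*, Mem. Amer. Math. Soc. 127 (1972).

[J2] B. E. Johnson, *Perturbations of Banach algebras*, Proc. London Math. Soc. 34 (1977).

[JKR] B. E. Johnson, R. V. Kadison, J. R. Ringrose, *Cohomology of operator algebras III*, Bull. Soc. Math. France 100 (1972).

[L] M. Lorentz, *The Hochschild cohomology of uniform Roe algebras*, arXiv preprint.

[LW] M. Lorentz, R. Willett, *Bounded derivations on uniform Roe algebras*, Rocky Mountain J. Math. 50 (2020).

[M] B. Magajna, *$C^*$-convex sets and completely bounded bimodule homomorphisms*, Proc. Roy. Soc. Edinburgh Sect. A 130 (2000).

[N] M. Neufang, *Geometry of $C^*$-algebras, the bidual of their projective tensor product, and completely bounded module maps*, arXiv preprint, 2018.

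[P] R. S. Phillips, *On linear transformations*, Trans. Amer. Math. Soc. 48 (1940).

[RT] I. Raeburn, J. L. Taylor, *Hochschild cohomology and perturbations of Banach algebras*, J. Funct. Anal. 25 (1977).

[R] M. Rørdam, *Classification of Nuclear, Simple $C^*$-algebras*, Encyclopaedia Math. Sci. 126, Springer, 2002.

[S] S. Sakai, *Derivations of simple $C^*$-algebras*, J. Funct. Anal. 2 (1968).

[SS] A. M. Sinclair, R. R. Smith, *Hochschild Cohomology of von Neumann Algebras*, Cambridge University Press, 1995.
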